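\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\tHam}{\widetilde{\Ham}}
\newcommand{\tphi}{\widetilde{\phi}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Manifolds without Calabi quasimorphisms]{Closed symplectic manifolds without Calabi quasimorphisms}
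\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the universal cover of the Hamiltonian group of a closed symplectic manifold need not carry a Calabi quasimorphism. There is none for any irrational symplectic torus, or for its product with any closed symplectic manifold.
\end{abstract}

\maketitle

\section{Introduction and Results}

The Calabi homomorphism, defined for Hamiltonian isotopies supported in a proper open subset of a closed symplectic manifold $M$, does not extend to a homomorphism on the universal cover $\tHam(M)$ of the Hamiltonian group. Indeed, Banyaga proved that this group is perfect, \cite{ba}. Entov and Polterovich discovered in \cite{ep1} that, for manifolds such as $\mathbb{CP}^n$, the Calabi homomorphisms of all displaceable open sets do extend to a single \emph{quasimorphism}. These Calabi quasimorphisms have since become a basic tool in Hofer's geometry, in symplectic intersection theory and in the study of the Poisson bracket, \cite{en,pr}.

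The list of manifolds which carry them has grown steadily. It includes those whose quantum homology, possibly after a deformation, has a field as a direct summand, \cite{os,ep3,us2,fooo}. By the work of Usher in \cite{us2}, this covers all toric manifolds and the point blow-ups of arbitrary closed symplectic manifolds. Py constructed Calabi quasimorphisms for all closed surfaces of positive genus, \cite{py1,py2}. For general manifolds there are two partial substitutes. Spectral invariants yield functions with the Calabi property which are only partial quasimorphisms, \cite{ep2}, and Shelukhin has constructed a nontrivial quasimorphism on $\tHam(M)$ for every closed $M$ which is not of Calabi type, \cite{sh}.

This leaves the basic existence problem of the subject: does every closed symplectic manifold carry a Calabi quasimorphism? Tori of dimension at least four are the usual test case; see \cite{en,pr} for discussions of existence. To our knowledge, no closed manifold has been shown to have no Calabi quasimorphism on $\tHam(M)$. In this paper we show that the answer is negative, and that almost every linear symplectic torus of dimension at least four is a counterexample.

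We first fix the definitions. Let $(M,\om)$ be closed, connected and of dimension $2n$, and set $\Vol(M)=\int_M\om^n$. A function $H\in C^\infty([0,1]\times M)$ determines a vector field by $\om(X_H,\cdot)=-dH_t$, a flow $\phi^t_H$, and an element $\tphi_H$ of $\tHam(M)$. We do not normalize $H$, and we write
$$
\Cal(H)=\int_0^1\int_M H_t\,\om^n\,dt .
$$
A function $\mu\colon\tHam(M)\to\R$ is a {\bf quasimorphism} if its defect
$$
D(\mu)=\sup_{g,h}|\mu(gh)-\mu(g)-\mu(h)|
$$
is finite. It is {\bf homogeneous} if $\mu(g^l)=l\mu(g)$ for all $g$ and all $l\in\Z$.

For an integer $m\geq2$, an open set $U\subset M$ is {\bf $m$-displaceable} if its closure has $m$ pairwise disjoint images under Hamiltonian diffeomorphisms. For $m=2$ this is the usual notion of displaceability. We say that a quasimorphism $\mu$ is {\bf $m$-Calabi} if
\begin{equation}\label{calabi}
\mu(\tphi_H)=\Cal(H)
\end{equation}
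whenever $H$ has compact support in $[0,1]\times U$ for some $m$-displaceable open set $U$. A {\bf Calabi quasimorphism} is a homogeneous $2$-Calabi quasimorphism. The condition becomes weaker as $m$ grows. We allow $m>2$ because some important quasimorphisms, such as those on the two-sphere from \cite{chmss}, satisfy \eqref{calabi} only on small sets.

Finally, an {\bf irrational torus} is a torus $\T^{2d}=\R^{2d}/\Z^{2d}$ with a constant symplectic form which is not a real multiple of a form with rational coefficients. Our main result is the following.

\begin{Theorem}\label{main}
Let $M$ be the product of an irrational torus and a closed connected symplectic manifold, which may be a point. Then there is no Calabi quasimorphism on $\tHam(M)$. More generally, there is no $m$-Calabi quasimorphism for any $m\geq2$.
\end{Theorem}

No continuity of the quasimorphism is assumed. The simplest example is the product of two $2$-tori whose areas have an irrational ratio. Each factor carries Py's quasimorphism, so the existence of a Calabi quasimorphism is not preserved by products. By \cite{us2}, it is not preserved by blowing down either.

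Theorem \ref{main} is deduced from a dynamical criterion, Theorem \ref{criterion}, which also applies to other manifolds. The same method gives a restriction on the Calabi quasimorphisms of manifolds which do have them (Theorem \ref{local}) and a restriction on \emph{all} homogeneous quasimorphisms of irrational tori (Theorem \ref{commutators}). It also rules out quasi-states which vanish on functions with displaceable support and satisfy the Poisson bracket inequality (Corollary \ref{states}).

The strategy has a parallel in Kerman's work on the displacement energy of stable coisotropic submanifolds, \cite{ke}. He considers autonomous Hamiltonians which depend only on the normal coordinates in Bolle's model neighborhood, \cite{bo}. Using Sikorav's curve shortening procedure, as in \cite{sc}, he factors their flows with the help of a displacing map, and then compares the outcome with a lower bound from Floer theory. We consider stable hypersurfaces which are \emph{not} displaceable, namely the aperiodic hypersurfaces of Zehnder, \cite{ze}, and Usher, \cite{us3}. The new observation is that the flow of a function of the normal coordinate can still be factored, for an arbitrarily long time, into a fixed number of pieces with displaceable supports. The defect of a quasimorphism then plays the role of the bound from Floer theory. The factorization uses the telescoping product from Banyaga's fragmentation lemma, \cite{ba}. The idea of testing a Calabi quasimorphism on an almost commuting partition of unity is due to Entov, Polterovich and Zapolsky, \cite{epz}. Apart from the normal form used in Theorem \ref{local}, our proofs are self-contained.

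\begin{Remark}
Irrationality is essential to our argument. For the standard torus, and for other rational tori, we obtain only a lower bound for the defect (Example \ref{rational}), and the existence problem remains open. We also do not rule out symplectic quasi-states which fail the Poisson bracket inequality.
\end{Remark}

\subsection{Organization}
In the next section we state the factorization result, Proposition \ref{key}, and use it to prove Theorem \ref{main}. The third section contains its other applications. Proposition \ref{key} is proved in the last section.

\section{The proof of Theorem \ref{main} (modulo Proposition \ref{key})}

\subsection{Collars and rotation numbers}

A {\bf collar} in $M$ is an open set $W\subset M$ together with a smooth proper map $y\colon W\to I$, where $I$ is either an open interval or the circle $\R/\Z$. In the second case we take $W=M$. The equation $\om(X_y,\cdot)=-dy$ defines a vector field on $W$. Its flow $\phi^t_y$ preserves the compact fibers of $y$ and so is defined for all time.

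An {\bf angle} is a smooth map $a\colon W\to\R/\Z$. We say that $a$ has {\bf rotation number} $\kappa$ if
$$
\frac1t\int_0^t da(X_y)\circ\phi^s_y\,ds\longrightarrow\kappa
$$
uniformly on $W$ as $t\to\infty$. The rotation numbers of the angles which have one form a subgroup $\Rot(y)$ of $\R$. The following averaging argument is standard in the theory of asymptotic cycles, \cite{sw}.

\begin{Lemma}\label{average}
For every nonzero $\kappa\in\Rot(y)$ and every $m\geq2$ there is an angle $a$ such that
\begin{equation}\label{slow}
|da(X_y)-\kappa|\leq\frac{|\kappa|}{4m}\quad\text{on } W.
\end{equation}
\end{Lemma}

\begin{proof}
Let $a_0$ have rotation number $\kappa$. Set $f=da_0(X_y)$, and consider the real-valued functions $\Delta_s=\int_0^s f\circ\phi^r_y\,dr$. They satisfy $d\Delta_s(X_y)=f\circ\phi^s_y-f$. Hence the angle
$$
a=a_0+\frac1t\int_0^t\Delta_s\,ds
$$
satisfies $da(X_y)=\Delta_t/t$. This yields \eqref{slow} when $t$ is large.
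\end{proof}

On a torus, we call an angle {\bf linear} if it has the form $x\mapsto\langle b,x\rangle$ for some $b\in\Z^{2d}$. We use the same term for its pullback to a product $\T^{2d}\times V$. If $a$ and $y$ are linear, then $da(X_y)$ is constant, and is the rotation number of $a$.

\begin{Lemma}\label{linear}
On an irrational torus there is a linear angle $y$ such that the constants $da(X_y)$, as $a$ ranges over the linear angles, form a dense subgroup of $\R$.
\end{Lemma}

\begin{proof}
Let $P$ be the inverse of the matrix of $\om$. For $y=\langle b,x\rangle$ we have $X_y=Pb$, and the subgroup in question is generated by the coordinates of $Pb$. It is dense unless $Pb$ is a real multiple of a rational vector.

Suppose that the latter holds for every $b\in\Z^{2d}$. Write $Pe_i=\lambda_ir_i$, where $\lambda_i\neq0$ and the $r_i$ form a basis of $\Q^{2d}$. For $i>1$, the vector $P(e_1+e_i)=\lambda_1r_1+\lambda_ir_i$ is a multiple of a rational vector, and so $\lambda_i/\lambda_1\in\Q$. Then $P/\lambda_1$ is a rational matrix, which contradicts the irrationality of the torus.
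\end{proof}

\subsection{Factoring long flows}\label{factor}

Fix a collar $(W,y)$ and an integer $m\geq 2$, and set $L=9m$. A {\bf profile} is a smooth function $k\colon I\to\R$ whose support is compact and is not all of $I$. We regard $k(y)$ as a smooth function on $M$ which vanishes outside $W$. Given a profile $k$, choose an open interval or arc $J$ which contains $\supp k$ and whose closure in $I$ is compact and different from $I$. Given also an angle $a$, we define the {\bf boxes}
$$
B_j=\Big\{x\in W \;\Big|\; y(x)\in J,\ \big|a(x)-\tfrac jL\big|<\tfrac3L\Big\},\qquad j=1,\dots,L,
$$
where $|\cdot|$ denotes the distance to $0$ in $\R/\Z$.

\begin{Proposition}\label{key}
Let $k$ be a profile, and let $a$ be an angle which satisfies \eqref{slow} for some $\kappa\neq0$.
\begin{enumerate}
\item[(i)] Each box $B_j$ is $m$-displaceable.
\item[(ii)] If $T>0$ satisfies
\begin{equation}\label{time}
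18m\,T\,|\kappa|\max|k'|\leq1,
\end{equation}
then there are functions $F^1,\dots,F^L$, with $F^j$ compactly supported in $[0,1]\times B_j$, such that
$$
\tphi_{Tk(y)}=\tphi_{F^1}\cdots\tphi_{F^L}
\quad\text{and}\quad
\sum_{j=1}^L\Cal(F^j)=T\int_Mk(y)\,\om^n .
$$
\item[(iii)] If $da(X_y)$ is constant, then on $W$ each $F^j$ is a function of $t$, $a$ and $y$ alone.
\end{enumerate}
\end{Proposition}

The number of factors does not depend on $T$, and $T$ may be as large as we like provided that $\kappa$ is small. The price is that the maps which displace the boxes are generated by Hamiltonians of size $1/|\kappa|$. The error terms of the partial quasimorphisms of \cite{ep2} are allowed to grow with this size, but the defect of a quasimorphism is not.

\subsection{The proof of Theorem \ref{main}}

We prove the following more general statement.

\begin{Theorem}\label{criterion}
Let $y\colon M\to\R/\Z$ be smooth, and let $\mu$ be an $m$-Calabi quasimorphism on $\tHam(M)$. Then
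\begin{equation}\label{defect}
D(\mu)\geq\frac{\Vol(M)}{972\,m^2\,|\kappa|}
\end{equation}
for every nonzero $\kappa\in\Rot(y)$. In particular, if $\Rot(y)$ is dense in $\R$, then no such $\mu$ exists.
\end{Theorem}

\begin{proof}
Choose profiles $k_1$ and $k_2$ on $\R/\Z$ with values in $[0,1]$ such that
\begin{equation}\label{profiles}
k_1+k_2=1\quad\text{and}\quad\max|k_i'|\leq3.
\end{equation}
For example, $k_1$ may rise from $0$ to $1$ along an arc of length $2/5$, equal $1$ on an arc of length $1/10$, fall along an arc of length $2/5$, and vanish on the remaining arc. Let $a$ be given by Lemma \ref{average}, and set $T=1/(54m|\kappa|)$. Then \eqref{time} holds for both profiles.

The Hamiltonian vector fields of $Tk_1(y)$ and $Tk_2(y)$ are opposite, so
$$
\tphi_{Tk_1(y)}\,\tphi_{Tk_2(y)}=1 .
$$
Applying Proposition \ref{key} to both factors, we obtain a relation
\begin{equation}\label{relation}
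\tphi_{H^1}\cdots\tphi_{H^{18m}}=1,\qquad\sum_{i=1}^{18m}\Cal(H^i)=T\Vol(M),
\end{equation}
in which each $H^i$ is compactly supported in an $m$-displaceable box. By \eqref{calabi} and the definition of the defect,
$$
|\mu(1)-T\Vol(M)|\leq(18m-1)D(\mu).
$$
We also have $|\mu(1)|\leq D(\mu)$. Hence $T\Vol(M)\leq18m\,D(\mu)$, which is \eqref{defect}.
\end{proof}

Now let $M=\T^{2d}\times V$, where the torus is irrational, and let $y$ be the pullback of the angle from Lemma \ref{linear}. The vector field $X_y$ is tangent to the torus factor, and $\Rot(y)$ is dense. Thus Theorem \ref{main} follows from Theorem \ref{criterion}, and it only remains to prove Proposition \ref{key}.

\begin{Example}\label{rational}
Consider $\T^4$ with the form $dp_1\wedge dq_1+\lambda\,dp_2\wedge dq_2$, where $\lambda>0$, and let $y=p_1+p_2$. Then $X_y=\p_{q_1}+\lambda^{-1}\p_{q_2}$, and $\Rot(y)$ contains $\Z+\lambda^{-1}\Z$. If $\lambda$ is irrational, there is no Calabi quasimorphism. If $\lambda=r/s$ in lowest terms, we can take $\kappa=1/r$ in \eqref{defect}, so any Calabi quasimorphism has defect at least $\lambda r/1944$. These lower bounds are unbounded on the rational numbers in any interval.
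\end{Example}

\begin{Example}
Let $\psi$ be a symplectomorphism of a closed connected symplectic manifold $(V,\om_V)$. Suppose that there is a smooth map $u\colon V\to\R/\Z$ with $u\circ\psi=u+\lambda$ for some irrational $\lambda$. Let $M$ be the product of a circle, with coordinate $y$, and the mapping torus
$$
(\R\times V)/\big((s+1,v)\sim(s,\psi(v))\big),
$$
equipped with the form $dy\wedge ds+\om_V$. Then $X_y=\p_s$, and the angles $s$ and $u+\lambda s$ have rotation numbers $1$ and $\lambda$. So $M$ has no Calabi quasimorphism. For $\psi(u,v)=(u+\lambda,v+u)$ on $\T^2$, this is the Kodaira--Thurston manifold.
\end{Example}

\section{Stable hypersurfaces, commutators and exact sets}

We collect here four further consequences of Proposition \ref{key}.

\subsection{Irrational hypersurfaces}

Let $N$ be a closed hypersurface in $M$. We call $N$ {\bf irrational} if there are a section $X$ of $\ker\om|_N$ and smooth maps $\theta_1,\theta_2\colon N\to\R/\Z$ such that $d\theta_1(X)=1$ and the time averages of $d\theta_2(X)$ along the flow of $X$ converge uniformly to an irrational constant. A torus on which $\om$ restricts to a constant form with no closed characteristics is an example. Usher found such hypersurfaces in many closed symplectic manifolds, including $K3$ surfaces, \cite{us3}. They are also present in small blow-ups of irrational tori.

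The closed form $d\theta_1$ makes $N$ stable. By the normal form for stable coisotropic submanifolds, \cite{bo}, a neighborhood $W$ of $N$ is symplectomorphic to
$$
\big(N\times(-r,r),\ \om|_N+dy\wedge d\theta_1\big)
$$
for some $r>0$, where $y$ is the second coordinate. In this model $X_y=X$. Therefore $(W,y)$ is a collar, and $\Rot(y)$ contains $1$ and an irrational number. No level of $y$ has a closed characteristic, so the energy-capacity inequality of \cite{us1} shows that $N$ is not displaceable. Nevertheless, Calabi quasimorphisms treat the flows of functions of $y$ as though it were.

\begin{Theorem}\label{local}
Let $N$ be an irrational hypersurface in a closed symplectic manifold $M$, and let $\mu$ be a homogeneous $m$-Calabi quasimorphism on $\tHam(M)$. Then
$$
\mu(\tphi_{k(y)})=\int_Mk(y)\,\om^n
$$
for every smooth function $k$ with compact support in $(-r,r)$.
\end{Theorem}

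\begin{proof}
Let $T$ be a positive integer. Since $\Rot(y)$ is dense, it contains a nonzero $\kappa$ which satisfies \eqref{time}. Lemma \ref{average}, Proposition \ref{key} and homogeneity then yield
$$
\Big|T\mu(\tphi_{k(y)})-T\int_Mk(y)\,\om^n\Big|\leq(9m-1)D(\mu).
$$
Divide by $T$ and let $T\to\infty$.
\end{proof}

\subsection{Commutators}

As in Sikorav's procedure, pairing each factor with the inverse of a translated copy produces commutators. This gives a statement about quasimorphisms which need not have any Calabi property.

\begin{Theorem}\label{commutators}
Let $M$ be as in Theorem \ref{main} and let $y$ be as in Lemma \ref{linear}. For every smooth $k\colon\R/\Z\to\R$, the element $\tphi_{k(y)}$ is a product of $36$ commutators in $\tHam(M)$. Consequently, every homogeneous quasimorphism on $\tHam(M)$ vanishes on all of these elements.
\end{Theorem}

\begin{proof}
Let $c=\sqrt2$. There is a constant $C>0$ such that $|1-e^{-2\pi ilc}|\geq C/|l|$ for all nonzero integers $l$. Dividing Fourier coefficients, we find a smooth function $u$ such that $k(y)-u(y)+u(y-c)$ is constant. Write $u$ as a sum of two profiles. The flows of functions of $y$ commute, so it suffices to show that
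$$
\tphi_{v(y)}\big(\tphi_{v(y-c)}\big)^{-1}
$$
is a product of $18$ commutators for every profile $v$.

Take $m=2$ and $T=1$, so that $L=18$. Choose a linear angle $a$ such that $\kappa=da(X_y)$ is nonzero and small enough for \eqref{time} to hold for $v$. Proposition \ref{key} gives $\tphi_{v(y)}=g_1\cdots g_L$, where $g_j=\tphi_{F^j}$.

Let $\sigma$ be the map obtained by following $X_a$ for time $-c/\kappa$. Since $dy(X_a)=-\kappa$, the symplectomorphism $\sigma$ satisfies $a\circ\sigma=a$ and $y\circ\sigma=y+c$. Conjugating by $\sigma$, we get
$$
\tphi_{v(y-c)}=h_1\cdots h_L,\qquad h_j=\tphi_{F^j\circ\sigma^{-1}} .
$$
Choose $G_j\colon\R/\Z\to\R$ with $G_j'=1$ on the closed arc of radius $3/L$ about $j/L$. The Hamiltonian diffeomorphism $\psi_j=\phi^{-c/\kappa}_{G_j(a)}$ preserves $a$ and agrees with $\sigma$ wherever $a$ lies in this arc. Hence $F^j\circ\sigma^{-1}=F^j\circ\psi_j^{-1}$. It follows that $h_j$ is conjugate to $g_j$ in $\tHam(M)$, and so $g_jh_j^{-1}$ is a commutator. The identity
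$$
g_j\,w\,h_j^{-1}=(g_jwg_j^{-1})(g_jh_j^{-1})
$$
now shows, by induction, that $g_1\cdots g_Lh_L^{-1}\cdots h_1^{-1}$ is a product of $L$ commutators.

For the last assertion, note that a quasimorphism is bounded on the set of products of $36$ commutators, and that this set contains every power $(\tphi_{k(y)})^l=\tphi_{lk(y)}$.
\end{proof}

\subsection{Exact sets}

For quasimorphisms defined on $\Ham(M)$ itself, the Calabi property is imposed in \cite{ep1} only on the displaceable open sets on which $\om$ is exact. Our boxes need not be of this kind, but in dimension four they can be divided into sets which are.

\begin{Theorem}
Let $M$ be an irrational torus of dimension four and let $m\geq2$. No quasimorphism on $\tHam(M)$ or on $\Ham(M)$ satisfies \eqref{calabi} for all $m$-displaceable open sets on which $\om$ is exact.
\end{Theorem}

\begin{proof}
A quasimorphism on $\Ham(M)$ pulls back to $\tHam(M)$, so we need only consider the latter group. We construct the relation \eqref{relation} using the angle $y$ from Lemma \ref{linear} and a linear angle $a$ with $\kappa=da(X_y)\neq0$.

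Let $F$ be one of the functions in this relation, and let $B$ be its box. The map $\Phi=(a,y)\colon\T^4\to\T^2$ is a surjective homomorphism, and $B=\Phi^{-1}(Q)$ for an open rectangle $Q$. Its differential is an isomorphism on the plane $E$ spanned by $X_a$ and $X_y$. Translation along $E$ therefore identifies $B$ with $Q\times Z$, where the fiber $Z$ is a finite union of $2$-tori. Choose a map $w\colon Z\to\R/\Z$ which is an affine submersion on each of these tori, and extend it to $B$ independently of the point of $Q$. Then $dw$ vanishes on $E$.

Write $1=\beta_1+\beta_2$ on $\R/\Z$, where $\beta_i$ has compact support in an open arc $A_i$, and set $B^i=B\cap w^{-1}(A_i)$. The set $B^i$ is the product of $Q$ and a finite union of annuli, so $H^2(B^i;\R)=0$ and $\om$ is exact on it. As a subset of $B$, it is $m$-displaceable. Define
$$
P_t=\beta_1(w)F_t\quad\text{and}\quad R_t=\big(\beta_2(w)F_t\big)\circ\phi^t_P .
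$$
By the composition formula \eqref{compose} below, $\tphi_F=\tphi_P\tphi_R$, and clearly $\Cal(F)=\Cal(P)+\Cal(R)$. The function $P$ is compactly supported in $B^1$. By Proposition \ref{key}(iii), the vector field $X_F$ takes values in $E$, and so $dw(X_P)=0$. Thus the flow of $P$ preserves both $B$ and $w$, and $R$ is compactly supported in $B^2$.

We obtain a relation like \eqref{relation} with $36m$ factors, each supported in an $m$-displaceable set on which $\om$ is exact. As before, a quasimorphism with the stated property would satisfy $T\Vol(M)\leq36m\,D(\mu)$ for $T=1/(54m|\kappa|)$. This is impossible, since $|\kappa|$ can be arbitrarily small.
\end{proof}

\subsection{Partitions of unity and quasi-states}

The symplectic quasi-states associated with the quasimorphisms of \cite{ep1} satisfy the Poisson bracket inequality
\begin{equation}\label{bracket}
|\zeta(F+G)-\zeta(F)-\zeta(G)|\leq K\sqrt{\max|\{F,G\}|}
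\end{equation}
for some constant $K$, \cite{epz}.

\begin{Corollary}\label{states}
Suppose that $\Rot(y)$ is dense for some smooth $y\colon M\to\R/\Z$. Then, for every $\epsilon>0$, there is a partition of unity on $M$ by $36$ functions whose supports are displaceable and whose pairwise Poisson brackets are bounded by $\epsilon$. Hence no functional $\zeta\colon C^\infty(M)\to\R$ with $\zeta(1)=1$ both satisfies \eqref{bracket} and vanishes on all functions with displaceable support.
\end{Corollary}

\begin{proof}
Take $m=2$ and $L=18$. Let $k_1,k_2$ be as in \eqref{profiles}, and let $\chi_1,\dots,\chi_L$ be a partition of unity on $\R/\Z$ with $\chi_j$ supported within distance $1/L$ of $j/L$. For a nonzero $\kappa\in\Rot(y)$, let $a$ be given by Lemma \ref{average}. The functions $k_i(y)\chi_j(a)$ form a partition of unity, and their supports are displaceable by Proposition \ref{key}(i). The bracket of any two of them is $da(X_y)$ times a fixed smooth function of $(a,y)$. It is therefore bounded by $C|\kappa|$, where $C$ is independent of $\kappa$. This proves the first assertion.

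Adding these functions one at a time and applying \eqref{bracket}, we would obtain $1\leq35K\sqrt{35\epsilon}$ for every $\epsilon>0$. This proves the second.
\end{proof}

\section{Proof of Proposition \ref{key}}

We use the notation of \S\ref{factor}.

\subsection{Step 1: displacing the boxes}

Since $y$ is proper, the closure of $B_j$ in $M$ is contained in the compact set
$$
C_j=\Big\{x\in W\;\Big|\;y(x)\in\overline J,\ \big|a(x)-\tfrac jL\big|\leq\tfrac3L\Big\}.
$$
The values of $a$ at two points of $C_j$ are within $6/L=2/(3m)$ of each other.

Because $\overline J$ is a compact interval or a proper closed arc, there is a smooth compactly supported function $G\colon I\to\R$ with $G'=1$ on $\overline J$. Let $\psi^t$ be the Hamiltonian flow of $G(y)$ on $M$. It preserves $y$ and agrees with $\phi^t_y$ on $y^{-1}(\overline J)$. Set $\tau=1/(m|\kappa|)$, and let $l$ be an integer with $1\leq l\leq m-1$. For $x\in C_j$ we have
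$$
a(\psi^{l\tau}(x))-a(x)=\int_0^{l\tau}da(X_y)(\phi^s_y(x))\,ds \mod 1.
$$
By \eqref{slow}, the integral differs from $l\tau\kappa=\pm l/m$ by at most $l/(4m^2)<1/(4m)$. Its distance from $\Z$ is therefore greater than $3/(4m)$, which exceeds $2/(3m)$. Hence $\psi^{l\tau}(C_j)\cap C_j=\emptyset$. It follows that the sets
$$
C_j,\ \psi^\tau(C_j),\ \dots,\ \psi^{(m-1)\tau}(C_j)
$$
are pairwise disjoint. This proves (i).

\subsection{Step 2: the factorization}

Recall that for any Hamiltonians $A$ and $A'$,
\begin{equation}\label{compose}
(\phi^t_A)^{-1}\circ\phi^t_{A'}\quad\text{is the flow of}\quad(A'_t-A_t)\circ\phi^t_A .
\end{equation}
Choose a smooth partition of unity $\chi_1,\dots,\chi_L$ on $\R/\Z$ with $\chi_j$ supported within distance $1/L$ of $j/L$. Set $S_0=0$ and $S_j=\chi_1+\dots+\chi_j$, so that $0\leq S_j\leq1$ and $S_L=1$. The autonomous functions
$$
A_j=T\,k(y)\,S_j(a),\qquad j=0,\dots,L,
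$$
extend by zero to smooth functions on $M$, with $A_0=0$ and $A_L=Tk(y)$. Define
$$
F^j_t=(A_j-A_{j-1})\circ\phi^t_{A_{j-1}}=\big(Tk(y)\chi_j(a)\big)\circ\phi^t_{A_{j-1}} .
$$
By \eqref{compose}, we have $\phi^t_{F^j}=(\phi^t_{A_{j-1}})^{-1}\circ\phi^t_{A_j}$. The product of these paths telescopes:
$$
\phi^t_{F^1}\circ\dots\circ\phi^t_{F^L}=\phi^t_{Tk(y)}\quad\text{for all } t\in[0,1].
$$
This gives the required identity in $\tHam(M)$. Hamiltonian flows preserve $\om^n$, so $\Cal(F^j)=\int_M(A_j-A_{j-1})\,\om^n$, and these numbers add up to $T\int_Mk(y)\,\om^n$.

\subsection{Step 3: locating the supports}

The vector field of $A_j$ vanishes outside the compact set $Y=y^{-1}(\supp k)$, so its flow preserves $Y$. On $W$ it is given by
\begin{equation}\label{field}
X_{A_j}=Tk'(y)S_j(a)\,X_y+Tk(y)S_j'(a)\,X_a .
\end{equation}
We have no control over the size of $X_a$. However, $da(X_a)=0$, so the second term does not change $a$. By \eqref{slow} and \eqref{time},
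$$
|da(X_{A_j})|\leq2T|\kappa|\max|k'|\leq\frac1{9m}=\frac1L .
$$
Thus, in time at most one, the flow of $A_{j-1}$ changes $a$ by at most $1/L$. The support of $Tk(y)\chi_j(a)$ lies in the part of $Y$ where $|a-j/L|\leq1/L$. Consequently, for all $t\in[0,1]$,
$$
\supp F^j_t\subset\Big\{x\in Y\;\Big|\;\big|a(x)-\tfrac jL\big|\leq\tfrac2L\Big\}.
$$
This is a compact subset of $B_j$, and (ii) follows.

\subsection{Step 4: the case of constant speed}

Suppose that $da(X_y)$ is equal to a constant $\kappa_0$. Then $dy(X_a)=-\kappa_0$. By \eqref{field}, along the flow of $A_j$ in $W$ we have
$$
\dot a=\kappa_0Tk'(y)S_j(a),\qquad\dot y=-\kappa_0Tk(y)S_j'(a).
$$
This is an autonomous system on $\R/\Z\times I$, so the value of $(a,y)$ at $\phi^t_{A_j}(x)$ depends only on $t$ and on its value at $x$. The formula for $F^j$ in Step 2 now gives (iii). This completes the proof of Proposition \ref{key}, and with it the proof of Theorem \ref{main}. \qed

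\end{document}
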